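\documentclass[12pt]{amsart}
\usepackage{indentfirst,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{CP}^{1}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
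\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Classification of Shrinking Sasaki--Ricci Solitons]{The Classification
of Gradient Shrinking Sasaki--Ricci Solitons of Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete gradient shrinking Sasaki--Ricci solitons of
dimension five with nonconstant potential, and in particular all noncompact
ones. Nothing is assumed about the curvature, the topology or the Reeb
foliation. Apart from the Heisenberg model, the simply connected solitons are
parametrized by three-dimensional Gorenstein canonical cones with a torus
action of rank two or three, together with a vector in the Lie algebra of the
torus which may lie outside the Reeb cone. In rank three there is no
obstruction to existence. In rank two the soliton exists exactly when an
explicit weighted sphere satisfies Troyanov's inequality. The proof applies to
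orbifolds, and so it also classifies the complete non-Einstein
K\"{a}hler--Ricci shrinker orbifold surfaces. We obtain smooth noncompact
irregular solitons which are not toric and have arbitrarily large second Betti
number and arbitrarily many moduli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Sasaki--Ricci flow of Smoczyk--Wang--Zhang \cite{SWZ} deforms the
transverse K\"{a}hler metric of a Sasakian manifold $(M,\xi,\eta,\Phi,g)$ by
its Ricci tensor. Its singularities are modeled on \emph{gradient shrinking
Sasaki--Ricci solitons}, which are the solutions of
\begin{equation}
\Ric^{T}+\operatorname{Hess}^{T}f=\lambda g^{T},\qquad \xi f=0,\qquad\lambda>0.
\label{eq:soliton}
\end{equation}
Using a $D$-homothety and adding a constant to $f$, we normalize
\begin{equation}
\lambda=2,\qquad R^{T}+|\nabla f|^{2}=4f.  \label{eq:normal}
\end{equation}
From now on a \emph{soliton} is a connected complete five-dimensional solution
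of \eqref{eq:soliton} and \eqref{eq:normal}. We allow $M$ to be an effective
orbifold, and fundamental groups are taken in the orbifold sense. Isomorphisms
preserve the Sasakian structure and $f$.

When the Reeb foliation of a smooth soliton is regular, its leaf space is a
K\"{a}hler--Ricci shrinker surface. There are exactly four noncompact ones, by
the work of Conlon--Deruelle--Sun \cite{CDS}, Cifarelli--Conlon--Deruelle
\cite{CCD}, Bamler--Cifarelli--Conlon--Deruelle \cite{BCCD} and Li--Wang
\cite{LW}. Chang--Lin--Qiu \cite{CLQ1} took up the noncompact solitons with an
arbitrary Reeb foliation. Assuming that $R^{T}$ is bounded, they proved
curvature estimates and a local splitting at infinity. In \cite{CLQ2} they
classified the regular solitons, reduced the developable quasi-regular case to
the regular one, and gave irregular examples. This left open the
classification for nondevelopable and for irregular foliations.

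We give the classification for all Reeb types, with no curvature hypothesis.
A compact Sasakian manifold is the link of an affine cone, and its Reeb field
has positive weights on the coordinate ring. The noncompact solitons turn out
to come from cones of the same kind, with $\xi$ allowed to have zero and
negative weights.

\begin{definition}
\label{def:triple}A \emph{cone triple} $(W,T,\xi)$ consists of the following.
\begin{enumerate}
\item $W$ is a normal affine threefold with an effective action of a compact
torus $T$ of rank two or three, with Lie algebra $\ft$. The invariant regular
functions are constant, and the weights of $\C[W]$ span a cone
$\sigma^{\vee}\subset\ft^{*}$ containing no line. The interior
$\sigma^{\circ}$ of the dual cone is the \emph{Reeb cone}.
\item $W$ has canonical singularities. Its smooth locus is simply connected
and carries a nowhere vanishing holomorphic $3$-form $\Omega$, homogeneous of
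some weight $\gamma\in\ft^{*}$.
\item $\xi\in\ft$ satisfies $\pr{\gamma}{\xi}=1$. Call a homogeneous function
$h$ of weight $u_{h}$ \emph{positive} if $\pr{u_{h}}{\xi}>0$. The common zero
set $Y_{\xi}$ of the positive functions has dimension at most one.
\end{enumerate}
\end{definition}

These objects have a finite description. In rank three, $W$ is the toric cone
over a lattice polygon (Example~\ref{ex:toric}), and we put $d(u)=1$. In rank
two, by Altmann--Hausen \cite{AH},
\begin{equation}
\C[W]=\bigoplus_{u}H^{0}\Bigl(\PP,\Bigl\lfloor\sum_{p\in\PP}\cD_{p}(u)\,p
\Bigr\rfloor\Bigr),\qquad \cD_{p}(u)=\min_{v\in\mathcal{V}_{p}}\pr{u}{v},
\label{eq:AH}
\end{equation}
where $u$ runs over the lattice points of $\sigma^{\vee}$. Each
$\mathcal{V}_{p}\subset\ft$ is a finite irredundant set of rational vectors,
equal to $\{0\}$ for all but finitely many $p$. Let $m_{p}$ be the largest
denominator of a vector in $\mathcal{V}_{p}$, and put
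$d(u)=\sum_{p}\cD_{p}(u)$.

In either rank, let $P_{\xi}=\{u\in\sigma^{\vee}:\pr{u}{\xi}=1\}$. There is a
vector $\zeta\in\ft$, unique modulo $\xi$, for which the probability measure
\begin{equation}
d\nu=\mathrm{const}\cdot e^{-\pr{u}{\zeta}}\,d(u)\,du\quad\text{on }P_{\xi}
\label{eq:nu}
\end{equation}
has barycenter $\gamma$ (Lemma~\ref{lem:zeta}). In rank two $P_{\xi}$ is a
segment or a half-line, and we define
\begin{equation}
b_{p}=1-\frac{1}{m_{p}}+\cD_{p}(\gamma)-\int_{P_{\xi}}\cD_{p}\,d\nu .
\label{eq:bp}
\end{equation}
These numbers are nonnegative by Jensen's inequality, and almost all of them
vanish.

\begin{definition}
A cone triple is \emph{stable} if it has rank three, or if it has rank two and
\begin{equation}
b_{p}<\sum_{p'\neq p}b_{p'}\qquad\text{for every }p\in\PP.  \label{eq:stable}
\end{equation}
\end{definition}

Inequality \eqref{eq:stable} is the condition of Troyanov \cite{Tro} and
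Luo--Tian \cite{LuT} for a spherical metric with at least three cone points, of
angles $2\pi(1-b_{p})$. Our main result is the following.

\begin{theorem}
\label{thm:main}\leavevmode
\begin{enumerate}
\item For every stable cone triple $(W,T,\xi)$ there is a simply connected
$T$-invariant soliton $M(W,T,\xi)$, with Reeb field $\xi$ and potential
$\eta(\zeta)+\mathrm{const}$, whose K\"{a}hler cone is equivariantly
biholomorphic to $W\setminus Y_{\xi}$.
\item Every simply connected soliton with nonconstant potential is isomorphic
either to the Heisenberg model or to $M(W,T,\xi)$ for a stable cone triple.
The triple is unique up to isomorphism.
\item $M(W,T,\xi)$ is a manifold if and only if $W\setminus Y_{\xi}$ is smooth.
It is compact if and only if $\xi\in\sigma^{\circ}$, and quasi-regular if and
only if $\xi$ generates a circle.
\end{enumerate}
\end{theorem}

The potential of a noncompact soliton is never constant, so the theorem covers
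all of them.

\begin{corollary}
\label{cor:topology}Every noncompact soliton is a quotient of the Heisenberg
model by a discrete group of automorphisms, or of some $M(W,T,\xi)$ with
$\xi\notin\sigma^{\circ}$ by a finite group of automorphisms. This
$M(W,T,\xi)$ is diffeomorphic to the complement of one circle in the link of
$W$.
\end{corollary}

The quasi-regular case extends the classification of shrinker surfaces to
orbifolds.

\begin{corollary}
\label{cor:orbifold}The complete simply connected gradient K\"{a}hler--Ricci
shrinker orbifolds of complex dimension two with nonconstant potential are the
Gaussian shrinker and the leaf spaces of the $M(W,T,\xi)$ for which $\xi$
generates a circle and $\zeta\notin\R\xi$. Nonisomorphic stable triples give
nonisomorphic shrinkers.
\end{corollary}

The list is much longer than in the regular case, even when $M$ is smooth.

\begin{corollary}
\label{cor:moduli}Let $k\geq3$, let $Q(z_{1},z_{2})$ be a product of $k$
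pairwise nonproportional linear forms, and let $t\leq0$. The hypersurface
$xy=Q(z_{1},z_{2})$, with $\xi$ acting on $(x,y,z_{1},z_{2})$ with weights
$(t,\frac{k}{2}-t,\frac12,\frac12)$, defines a smooth noncompact nontoric
soliton with second Betti number $k-1$. It is irregular if $t$ is irrational.
For fixed $k$ and $t$ these solitons have $k-3$ complex moduli.
\end{corollary}

Condition \eqref{eq:stable} does exclude smooth noncompact candidates; see
Example~\ref{ex:unstable}.

\begin{remark}
The main new content is the case $\xi\notin\sigma^{\circ}$. Compact toric
solitons were constructed by Futaki--Ono--Wang \cite{FOW}. In the compact case
of rank two, \eqref{eq:stable} is a form of the barycenter criterion of
Ilten--S\"{u}ss \cite{IS}, and existence belongs to the Yau--Tian--Donaldson
theory of \cite{CS,HL,Li}. For smooth noncompact K\"{a}hler--Ricci shrinkers,
Sun--Zhang \cite{SZ} proved algebraicity by means of K\"{a}hler quotients and
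conjectured a correspondence with K-polystability. Toric constructions are
given in \cite{BCCD,WZ}, and uniqueness theorems in \cite{Cif,Esp,CD}. None of
these results on noncompact shrinkers is used below. We do not classify the
compact Sasaki--Einstein spaces whose automorphism group has rank one.
\end{remark}

The proof has three steps. First, an integer attached to the level sets of $f$
drops at every high critical level. Hence $f$ has a compact critical set, and
a K\"{a}hler cut shows that the cone is algebraic. Second, we change the Reeb
field while keeping the CR structure, following Apostolov--Calderbank
\cite{AC} and C.~Li \cite{Li}. The soliton equation becomes a weighted
Monge--Amp\`{e}re equation on a compact Fano orbifold, with a weight that
vanishes on part of the moment polytope. A partial Legendre transform reduces
the relevant envelopes and energies to potential theory on $\PP$. This gives
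\eqref{eq:stable}, uniqueness, and a coercivity estimate that is uniform as
the weight degenerates. Third, we solve the equation for positive weights and
pass to the limit. A gradient estimate which improves where the weight
degenerates makes the limit complete.

\textbf{Organization.} Section~\ref{sec:prelim} sets up the weighted equation
and the Legendre transform. Section~\ref{sec:cone} attaches a cone triple to a
soliton. Section~\ref{sec:unique} shows that the triple is stable and
determines the soliton. Section~\ref{sec:exist} constructs the solitons.
Section~\ref{sec:examples} completes the proofs and discusses examples.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Sasaki--Ricci Solitons}

We refer to \cite{BG} for Sasakian geometry, and write
$L_{f}=\Delta-\pr{\nabla f}{\nabla\,\cdot\,}$. The following facts are
\cite[Lemmas~3.2--3.4 and Proposition~3.2]{CLQ1}. Their proofs use the maximum
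principle and comparison along minimizing geodesics, which hold equally on
complete orbifolds \cite[Section~2]{KL}.

\begin{proposition}
\label{prop:basic}On a soliton, either the Reeb flow has compact closure in
the isometry group and $f$ is proper on $M$, or the Reeb flow is a proper
$\R$-action and $f$ is proper on $M/\R$. Moreover $R^{T}\geq0$, and $M$ is
transversely flat if $R^{T}$ vanishes somewhere. In particular
\begin{equation}
f\geq0,\qquad|\nabla f|^{2}\leq4f,\qquad L_{f}f=4(2-f).  \label{eq:basic}
\end{equation}
\end{proposition}

Integrating the last identity over sublevel sets, in $M$ or in $M/\R$
respectively, gives $\int_{\{f<t\}}(f-2)e^{-f}\leq0$. Therefore
\begin{equation}
\int fe^{-f}\leq2\int e^{-f}<\infty.  \label{eq:mean}
\end{equation}

Let $X=M\times\R^{+}$ be the K\"{a}hler cone and let $\vp=\log r^{2}$, so that
$\ddb\vp=d\eta$. Equation \eqref{eq:soliton} has two parts. One says that the
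contact vector field with Hamiltonian $f$ is Killing. The other is
$\Ric(d\eta)+\ddb f=d\eta$, which says that the volume form
\begin{equation}
e^{\vp-f}\,\ii\partial\vp\wedge\overline{\partial}\vp\wedge(\ddb\vp)^{2}
\label{eq:volume}
\end{equation}
has zero Ricci form. If $M$ is simply connected, \eqref{eq:volume} is the
volume form $|\Omega|^{2}$ of a nowhere vanishing holomorphic $3$-form. The
local groups then contain no reflections, so the orbifold structure of $X$ is
determined by the underlying complex space.

\subsection{The Weighted Equation}

Let a torus $T$ act on a three-dimensional complex orbifold with a nowhere
vanishing holomorphic $3$-form $\Omega$ of weight $\gamma$. For $v\in\ft$ let
$e^{sv}$ denote the flow of $-\frac12Jv$. Thus
$|h|^{2}(e^{v}x)=e^{\pr{u_{h}}{v}}|h|^{2}(x)$ for homogeneous holomorphic $h$.
For an invariant function $\vp$ put
\[
\omega_{\vp}=\ddb\vp,\qquad
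\pr{\mu_{\vp}(x)}{v}=\frac{d}{ds}\Big|_{s=0}\vp(e^{sv}x).
\]
Let $G$ be a function on a cone in $\ft^{*}$, homogeneous of degree $-4$. For
an invariant strongly pseudoconvex hypersurface $S=\{\vp=0\}$ consider
\begin{equation}
G(\mu_{\vp})\,\ii\partial\vp\wedge\overline{\partial}\vp\wedge\omega_{\vp}^{2}
=c\,|\Omega|^{2}\quad\text{along }S,  \label{eq:CR}
\end{equation}
where $c>0$ is a constant. If $\vp$ is multiplied by a positive function $a$,
the first factor on the left is multiplied by $a^{-4}$ and the rest by
$a^{4}$. So \eqref{eq:CR} depends only on $S$; compare \cite{AC,Li}.

Call $\chi\in\ft$ \emph{normalized} if $\pr{\gamma}{\chi}=1$. For normalized
$\chi$, a \emph{$\chi$-potential} is an invariant function with
$\vp(e^{s\chi}x)=\vp(x)+s$. It is \emph{K\"{a}hler} if it is smooth and
$\omega_{\vp}$ is positive transversally to $\chi$ and $J\chi$. If $S$ is
defined by a K\"{a}hler $\chi$-potential, then \eqref{eq:CR} holds off $S$ as
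well, with right side $ce^{-\vp}|\Omega|^{2}$. Taking Ricci forms, and
differentiating along $e^{sv}$, we obtain the transverse identities
\begin{equation}
\Ric(\omega_{\vp})=\omega_{\vp}+\ddb\log G(\mu_{\vp}),\qquad
L\pr{\mu_{\vp}}{v}=\pr{\gamma-\mu_{\vp}}{v}.  \label{eq:identities}
\end{equation}
Here $Lw=\tr_{\omega_{\vp}}\ddb w+\pr{\partial w}{\partial\log G(\mu_{\vp})}$
on invariant functions. The field $V_{v}=\nabla^{1,0}\pr{\mu_{\vp}}{v}$ is the
transverse holomorphic field induced by $v$.

By \eqref{eq:volume}, the Sasakian structure on $S$ with normalized Reeb field
$\xi$ solves \eqref{eq:soliton}, with $\lambda=2$ and potential $\eta(\zeta)$,
if $S$ solves \eqref{eq:CR} for
\begin{equation}
G_{0}(u)=\pr{u}{\xi}^{-4}\exp\Bigl(-\frac{\pr{u}{\zeta}}{\pr{u}{\xi}}\Bigr),
\qquad\pr{u}{\xi}>0.  \label{eq:G0}
\end{equation}
Conversely, a simply connected soliton solves this equation in its own cone,
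and there $L=\frac14L_{f}$ for $\chi=\xi$.

\subsection{Cone Triples and the Partial Legendre Transform}

Fix a cone triple, with vertex $0\in W$. Since the singularities are
canonical, $\gamma$ is an interior point of $\sigma^{\vee}$. Away from $0$,
$W$ is locally the product of a disc and a surface with a canonical
singularity, so $W\setminus\{0\}$ is an orbifold.

\begin{lemma}
\label{lem:zeta}There is a vector $\zeta$, unique modulo $\xi$, for which the
measure \eqref{eq:nu} is finite and has barycenter $\gamma$. It can be chosen
in $\sigma^{\circ}$.
\end{lemma}

\begin{proof}
The function $\zeta\mapsto\int_{P_{\xi}}e^{-\pr{u-\gamma}{\zeta}}d(u)\,du$ on
$\ft/\R\xi$ is strictly convex where it is finite. Since $d$ is concave, and
positive in the interior of $P_{\xi}$, the function is finite exactly when
$\zeta$ is positive on $(\sigma^{\vee}\cap\xi^{\perp})\setminus\{0\}$. This is
the image of $\sigma^{\circ}$. The function tends to infinity at the boundary
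of this set by Fatou's lemma, and at infinity because $\gamma$ is interior.
Its unique critical point is the required vector.
\end{proof}

We fix such a $\zeta\in\sigma^{\circ}$ and extend $G_{0}$ by zero to a
continuous function on $\sigma^{\vee}\setminus\{0\}$. A \emph{weight function}
is a nonzero continuous $G\geq0$ on $\sigma^{\vee}\setminus\{0\}$, homogeneous
of degree $-4$. For normalized $\chi\in\sigma^{\circ}$, let $\nu_{G}$ be the
probability measure proportional to $G(u)d(u)\,du$ on
$P_{\chi}=\{u\in\sigma^{\vee}:\pr{u}{\chi}=1\}$. We call $G$ \emph{balanced} if
$\nu_{G}$ has barycenter $\gamma$.

If $\Theta$ is homogeneous of degree one, then $\Theta Gd$ has degree
$-\dim\ft$, so its integral over a cross-section of the cone, for the natural
measure, does not depend on the cross-section. Hence being balanced does not
depend on $\chi$, and neither does $\int\Theta\,d\nu_{G}$ for balanced $G$. For
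$G_{0}$ we may also use the cross-section $P_{\xi}$. Thus $G_{0}$ is balanced,
and $\nu$ can be replaced by $\nu_{G_{0}}$ in \eqref{eq:bp}. For any balanced
$G$ we define $b_{p}(G)$ by \eqref{eq:bp} with $\nu_{G}$.

Fix an invariant strongly pseudoconvex link of $W$, smooth in the orbifold
sense. For normalized $\chi\in\sigma^{\circ}$ let $\vp_{0}$ be the
$\chi$-potential vanishing on it, and put $\omega_{0}=\omega_{\vp_{0}}$. For
nonconstant homogeneous $h$ put
\[
\psi_{h}=\frac{\log|h|^{2}}{\pr{u_{h}}{\chi}}.
\]
If $x_{1},\ldots,x_{n}$ are homogeneous generators of $\C[W]$, then
$\vp_{0}=\max_{j}\psi_{x_{j}}+O(1)$.

Unless stated otherwise, $\chi$ is a fixed \emph{rational} normalized vector of
$\sigma^{\circ}$, and
\[
P=P_{\chi},\qquad P_{+}=\{u\in P:\pr{u}{\xi}>0\}.
\]
The quotient $N$ of $W\setminus\{0\}$ by the corresponding $\C^{*}$-action is a
compact Fano orbifold, and $\chi$-potentials are invariant metrics on its
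anticanonical bundle. The form $e^{-\vp}|\Omega|^{2}$ induces a measure on $N$,
which we denote by $e^{-\vp}$.

In rank two let $B=\PP$, and let $\Sigma\subset B$ be a nonempty finite set
outside which $\cD_{p}=0$. Let $\varpi$ be the round area form of mass one, and
let $\Gamma_{p}\leq0$ be the logarithm of the squared chordal distance to $p$,
so that $\frac{1}{2\pi}\ddb\Gamma_{p}=\delta_{p}-\varpi$. In rank three let $B$
be a point of mass one and let $\Sigma$ be empty; all derivatives along $B$ are
then zero. In both cases $W$ has a Zariski open subset
$W^{\circ}=(B\setminus\Sigma)\times T_{\C}$, on which invariant functions are
functions of $(z,s)\in(B\setminus\Sigma)\times\ft$. Up to a constant, the
measure $e^{-\vp}$ pushes forward to
\begin{equation}
\exp\Bigl(-\vp+\pr{\gamma}{s}+\sum_{p\in\Sigma}a_{p}\Gamma_{p}\Bigr)\,\varpi\,ds
\quad\text{on }B\times\ft/\R\chi.  \label{eq:measure}
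\end{equation}
In rank two, $\sum a_{p}p$ is the divisor of a rational $1$-form on $\PP$. A
vector $v\in\mathcal{V}_{p}$ with denominator $m$ corresponds to a prime
divisor of $W$, along which $\Omega$ has order $m(a_{p}+1+\pr{\gamma}{v})-1$;
see \cite{PS}. These orders vanish, so $a_{p}+1+\cD_{p}(\gamma)=1/m_{p}$.
Consequently
\begin{equation}
b_{p}(G)=-a_{p}-\int\cD_{p}\,d\nu_{G},\qquad
\sum_{p}b_{p}(G)=2-\int d(u)\,d\nu_{G}.  \label{eq:bsum}
\end{equation}

For a $\chi$-potential $\vp$ and $u\in P$ define functions on
$B\setminus\Sigma$ by
\begin{equation*}
\vp_{u}(z)=\inf_{s}\bigl(\vp(z,s)-\pr{u}{s}\bigr),\qquad
\rho_{u}=-\sum_{p}\cD_{p}(u)\Gamma_{p},\qquad v_{u}=\vp_{u}-\rho_{u}.
\end{equation*}
Both $\vp_{u}$ and $\rho_{u}$ are concave in $u$.

\begin{lemma}
\label{lem:slices}Suppose that either
\begin{enumerate}
\item[(a)] $\vp$ is a K\"{a}hler $\chi$-potential on $W\setminus\{0\}$, and
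$P'=P$; or
\item[(b)] $\vp$ is a K\"{a}hler $\chi$-potential on $W\setminus Y_{\xi}$ with
$\mu_{\vp}\in P_{+}$ and $\psi_{h}-C_{h}\leq\vp\leq\vp_{0}+C$ for all positive
$h$, and $P'=P_{+}$.
\end{enumerate}
Then for each $z\notin\Sigma$ the map $\mu_{\vp}(z,\cdot)$ is a diffeomorphism
of $\ft/\R\chi$ onto the interior of $P'$. For $u$ in this interior $v_{u}$ is
bounded, and $\theta_{u}=d(u)\varpi+\frac{1}{2\pi}\ddb v_{u}$ is a positive
measure on $B$ of mass $d(u)$, with no mass on $\Sigma$. In the coordinates
$(z,u)$ the measure $\omega_{\vp}^{2}$ is a constant multiple of
$\theta_{u}\,du$. Finally,
\begin{equation}
\vp_{0}=\max_{u\in P}\bigl(\rho_{u}+\pr{u}{s}\bigr)+O(1).  \label{eq:ref}
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in P$ be rational and let $k$ be sufficiently divisible. A divisor of
nonnegative degree on $\PP$ has no base points. So by \eqref{eq:AH} the maximum
of $\psi_{h}$ over a basis of the functions of weight $ku$ is
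$\rho_{u}+\pr{u}{s}+O(1)$. This is trivial in rank three. Since $\rho_{u}$ is
piecewise affine in $u$, with finitely many rational break points,
\eqref{eq:ref} follows.

The same comparison bounds $v_{u}$ from above, and bounds it from below for
rational $u\in P'$. Concavity gives the lower bound for every interior $u$. The
function $\vp(z,\cdot)-\pr{\gamma}{\cdot}$ is smooth and strictly convex on
$\ft/\R\chi$. Hence $\mu_{\vp}(z,\cdot)$ maps onto the interior of the set
where $\vp_{u}(z)$ is finite, which is the interior of $P'$.

The $z\bar z$-derivative of $\vp_{u}$ is the Schur complement of the
$s$-Hessian in the complex Hessian of $\vp$. This gives the positivity of
$\theta_{u}$ and the formula for $\omega_{\vp}^{2}$. A bounded
$d(u)\varpi$-subharmonic function extends across $\Sigma$ and puts no mass
there.
\end{proof}

\subsection{Results from Potential Theory}

For a balanced weight function $G$, define the energy $E_{G}$ and the Ding
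functional $\mathbf{D}_{G}$ on K\"{a}hler $\chi$-potentials on
$W\setminus\{0\}$ by $E_{G}(\vp_{0})=0$ and
\[
dE_{G}(\dot\vp)=\frac{\int_{N}\dot\vp\,G(\mu_{\vp})\omega_{\vp}^{2}}
{\int_{N}G(\mu_{\vp})\omega_{\vp}^{2}},\qquad
\mathbf{D}_{G}(\vp)=-E_{G}(\vp)-\log\int_{N}e^{-\vp}.
\]
Since $G$ is balanced, $\mathbf{D}_{G}$ is invariant under $T_{\C}$. A
\emph{subgeodesic} is a family $\Phi_{t}$ of $\chi$-potentials such that
$\Phi_{\tau+\bar\tau}(x)$ is plurisubharmonic in $(\tau,x)$. We use the
following known results.

\begin{enumerate}
\item[(P1)] (Berndtsson \cite{Ber}; \cite[Theorem~11.1]{BBEGZ}.) Along a
subgeodesic, the function $-\log\int_{N}e^{-\Phi_{t}}$ is convex. The unbounded
case follows from the bounded one by using $\max(\Phi_{t},\vp_{0}-j)$.

\item[(P2)] (Berman--Witt Nystr\"{o}m \cite{BWN}, Han--Li \cite{HL}.) Let $G$
be smooth, positive and balanced. Suppose there are $\delta,C>0$ such that
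every K\"{a}hler potential has a $T_{\C}$-translate $\vp$ with
$\mathbf{D}_{G}(\vp)\geq\delta\bigl(\sup(\vp-\vp_{0})-E_{G}(\vp)\bigr)-C$. Then
$\mathbf{D}_{G}$ has a minimizer, which is a K\"{a}hler potential and solves
\eqref{eq:CR}. The references treat arbitrary log Fano pairs. For an orbifold,
the regularity proof of \cite{HL} is run in uniformizing charts in place of a
resolution, as in \cite{LiT}, and gives smoothness in the orbifold sense.

\item[(P3)] (Openness \cite{FJ} and semicontinuity \cite{DK}.) Let $w_{j}$ be
$\omega_{0}$-plurisubharmonic on $N$, with $\sup w_{j}$ and
$\int e^{-w_{j}}\omega_{0}^{2}$ bounded above. Then a subsequence of
$e^{-w_{j}}$ is bounded in $L^{p}$ for some $p>1$.

\item[(P4)] (Yau, Ko\l odziej; see \cite{EGZ,BG}.) If $F>0$ is smooth on $N$
and $\int F\omega_{0}^{2}=\int\omega_{0}^{2}$, then
$(\omega_{0}+\ddb v)^{2}=F\omega_{0}^{2}$ has a unique smooth K\"{a}hler
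solution with $\sup v=0$. For any $p>1$ it is bounded in terms of
$\|F\|_{L^{p}}$.

\item[(P5)] (Troyanov \cite{Tro}.) On $\PP$ put
$\|v\|^{2}=\frac{1}{2\pi}\int\ii\partial v\wedge\overline{\partial}v$. If
$0\leq b'<b<1$, then
\[
\log\int\exp\Bigl(-v-b'\sum_{p\in\Sigma}\Gamma_{p}\Bigr)\varpi\leq
-\int v\,\varpi+\frac{\|v\|^{2}}{4(1-b)}+C.
\]

\item[(P6)] (Classical.) On a Riemann surface, the Laplacian of the
subharmonic envelope of a continuous obstacle is carried by the contact set.
If $v'\leq v$ are locally bounded and subharmonic, then
$\Delta v'\leq\Delta v$ as measures on $\{v'=v\}$.
\end{enumerate}

\section{The Affine Cone of a Soliton}
\label{sec:cone}

In this section $M$ is a simply connected soliton.

\subsection{Proper Reeb Flows}

\begin{lemma}
\label{lem:heisenberg}If the Reeb flow is a proper $\R$-action, then $M$ is the
Heisenberg model.
\end{lemma}

\begin{proof}
A principal $\R$-bundle has a section, so the K\"{a}hler form $\omega$ of
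$Z=M/\R$ is exact. Since $f$ is proper on $Z$, the Killing field $J\nabla f$
generates a relatively compact group. Averaging a primitive of $\omega$ gives a
vector field $E$ with $\mathcal{L}_{E}\omega=\omega$ and $[E,J\nabla f]=0$. Then
$d(Ef)=df$, so $Ef=f-c$ with $c=\min f$. The flow of $E$ is therefore complete,
and $\operatorname{Vol}\{f<c+t\}$ is proportional to $t^{2}$.

It follows that the mean of $f$ with respect to $e^{-f}$ is $c+2$. By
\eqref{eq:mean} we have $c=0$, so $R^{T}$ vanishes at a minimum point. Thus $Z$
is flat and simply connected. It is the Gaussian shrinker, and $M$ is its
Heisenberg lift.
\end{proof}

\subsection{Critical Points of the Potential}

Assume from now on that the Reeb flow has compact closure. Then $f$ is proper,
so the automorphism group of $M$ is compact. Let $T$ be a maximal torus of it.
Its rank is at most three, and $\ft$ contains the central elements $\xi$ and
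$\zeta$, where $\eta(\zeta)=f$. We assume that the rank is at least two, which
is automatic when $f$ is not constant. The torus preserves $|\Omega|^{2}$, so
$\Omega$ has a weight $\gamma$, and $\pr{\gamma}{\xi}=1$ by \eqref{eq:volume}.

Put $\mu=\mu_{\log r^{2}}$, so that $\pr{\mu}{v}=\eta(v)$. The moment map
$r^{2}\mu$ of $X$ is proper as a map into the half-space
$\{\pr{\cdot}{\xi}>0\}$. By the convexity theorem \cite[Theorem~4.3]{LMTW} its
fibers are connected, and $\Pi=\mu(M)$ is closed, convex and locally
polyhedral. The linear function $\zeta$ is proper and nonnegative on $\Pi$,
whence
\begin{equation}
|\mu|\leq C(1+f).  \label{eq:mugrowth}
\end{equation}
Integrate the second identity in \eqref{eq:identities} against
$\vartheta(f/R)e^{-f}$, where $\vartheta$ is a cutoff function. By
\eqref{eq:basic}, $L_{f}\vartheta(f/R)$ is bounded uniformly in $R$. Letting
$R\to\infty$ and using \eqref{eq:mean} and \eqref{eq:mugrowth}, we get
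\begin{equation}
\int_{M}(\mu-\gamma)e^{-f}=0.  \label{eq:bary}
\end{equation}
In particular $\gamma$ lies in the relative interior of $\Pi$.

The flow $e^{sv}$ projects to a constant multiple of the gradient flow of
$\eta(v)$ on $M$, and $\frac{d}{ds}\log r^{2}=\eta(v)$ along it. For $v=\zeta$
it is complete, by \eqref{eq:basic}. For any $v$ and large $C$, the function
$\eta(v-C\zeta)$ has compact superlevel sets, so the flow of $v-C\zeta$ is
forward complete. These flows commute. Hence every $e^{sv}$ is complete, and
$T_{\C}$ acts on $X$.

\begin{proposition}
\label{prop:finite}The critical set of $f$ is compact. In rank three, $\Pi$ has
finitely many edges.
\end{proposition}

\begin{proof}
We may assume that $M$ is noncompact. We use the local normal form and Morse
theory of moment maps; for orbifolds see \cite{LT}.

Suppose the rank is three. The primitive inner normal $v$ of a facet of the
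cone over $\Pi$ fixes a divisor of $X$ and acts on its normal line with weight
one. Since $\Omega$ does not vanish there, $\pr{\gamma}{v}=1$. As $\gamma$ is
interior, the set $\{v:v\geq0\text{ on }\Pi,\ \pr{\gamma}{v}=1\}$ is compact,
and it contains only finitely many lattice points. So $\Pi$ has finitely many
faces. The critical points of $f$ lie over the faces on which $\zeta$ is
constant, and these faces are compact.

Suppose the rank is two. Then $\xi$ and $\zeta$ span $\ft$, and the critical
set is the union of the one-dimensional orbits. The function $f$ is proper and
Morse--Bott, with even indices and coindices. Hence it has no local maximum,
and no local minimum other than its minimum set. Every other critical component
is a single orbit, at which $\operatorname{Hess}^{T}f$ has two complex
eigenlines with eigenvalues $\alpha_{+}>0>-\alpha_{-}$.

For a regular value $t$, the quotient $\{f=t\}/T$ is a compact orbifold Riemann
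surface. Let $n(t)\geq0$ be the sum, over its points, of the order of the
isotropy group minus one. At a critical orbit as above, the isotropy group $H$
acts faithfully on the slice $\C^{2}$, as a one-dimensional subgroup of
$U(1)^{2}$. Its identity component has integer weights $(k_{+},-k_{-})$, a
positive multiple of $(\alpha_{+},-\alpha_{-})$. The isotropy groups along the
two axes have orders $|\pi_{0}(H)|k_{\pm}$.

When $t$ increases across the critical value, the point of the descending axis
is replaced by the point of the ascending axis. The gradient flow matches all
remaining points and preserves their isotropy groups. So this orbit changes
$n(t)$ by $|\pi_{0}(H)|(k_{+}-k_{-})$. If the critical value exceeds $2$, then
$\Delta f<0$ on the orbit by \eqref{eq:basic}, and so $k_{+}<k_{-}$. The
nonnegative integer $n(t)$ thus drops at every critical value greater than
$2$. There are only finitely many such values.
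\end{proof}

\begin{lemma}
\label{lem:decay}If $h$ is a positive homogeneous holomorphic function on $X$,
then $|h|^{2}\leq Ce^{-cf}$ on $M$ for some $C,c>0$.
\end{lemma}

\begin{proof}
Along the projection of $e^{s\zeta}$ to $M$ we have
\[
\frac{d}{ds}\log|h|^{2}=\pr{u_{h}}{\zeta}-\pr{u_{h}}{\xi}f,\qquad
\frac{df}{ds}=\frac14|\nabla f|^{2}\leq f.
\]
So $\log|h|^{2}+cf$ is nonincreasing on $\{f\geq R\}$, for $c$ small and $R$
large. By Proposition~\ref{prop:finite} every trajectory in this set comes from
the compact set $\{f=R\}$.
\end{proof}

\subsection{Algebraicity}

\begin{theorem}
\label{thm:cone}The homogeneous holomorphic functions on $X$ span a finitely
generated algebra. If $W$ is its spectrum, then $(W,T,\xi)$ is a cone triple,
$X=W\setminus Y_{\xi}$, and $\zeta$ agrees modulo $\xi$ with the vector of
Lemma~\ref{lem:zeta}. The $\chi$-potential $\vp$ vanishing on $M$ satisfies
condition \textup{(b)} of Lemma~\ref{lem:slices}, and $\omega_{\vp}$ is
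complete on $N^{\circ}=X/\C^{*}$.
\end{theorem}

\begin{proof}
(i) \emph{$X$ is quasi-affine.} The cone over a compact Sasakian orbifold is an
affine variety with its vertex removed, and tori of automorphisms act
algebraically on it \cite{BG}. This settles the compact case. In the noncompact
case we use a K\"{a}hler cut \cite{BGL}.

Take $R$ larger than all critical values of $f$. Choose an integral vector $v$
whose direction is close to that of $R\xi-\zeta$, and in rank three require $v$
to be nonconstant on each edge of $\Pi$. By \eqref{eq:mugrowth}, $\eta(v)$ has
compact superlevel sets. Its critical points are the one-dimensional orbits,
and it is positive on them.

Let the circle act on the K\"{a}hler cone $X\times\C$, by $v$ on $X$ and with
weight $-1$ on the coordinate $w$. The action is locally free on the zero level
$\{r^{2}\eta(v)=|w|^{2}\}$, which is a cone with compact link. So the
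K\"{a}hler quotient $\overline{X}$ is the cone over a compact Sasakian
orbifold. For any $x\in X$, the function $\eta(v)$ increases along $e^{sv}x$ to
a critical value, which is positive. Hence the convex function
$r^{2}(e^{sv}x)+e^{-s}$ attains its minimum. This means that the
$\C^{*}$-orbit of $(x,1)$ meets the zero level. Therefore $X$ is equivariantly
biholomorphic to the Zariski open subset $\{w\neq0\}$ of $\overline{X}$.

(ii) \emph{The variety $W$.} The variety $X$ is birational to
$B\times T_{\C}$, where $B$ is a point or a curve. Its smooth locus is simply
connected, so $B$ is rational. By Knop's theorem \cite{Kno}, a normal
unirational variety with a torus action of complexity at most one has a
finitely generated ring of regular functions. Let $W=\operatorname{Spec}\C[X]$.
It is normal, and $X$ is an open subset whose complement has codimension at
least two.

Every $T_{\C}$-orbit in $X$ meets the compact set $\{f\leq R\}\subset M$, so
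invariant holomorphic functions are constant. If $\sigma^{\vee}$ contained a
line, some product of homogeneous functions of nonzero weight would be a
nonzero constant. But on the simply connected space $X$, a nowhere vanishing
homogeneous function has a logarithm and hence has weight zero. Thus
Definition~\ref{def:triple}(1) holds. Homogeneous holomorphic functions on $X$
extend to $W$ and are therefore regular. In particular $W$ does not depend on
the cut.

(iii) \emph{$X=W\setminus Y_{\xi}$.} The plurisubharmonic function $\log r^{2}$
extends across a set of codimension two, so it is locally bounded above on $W$.
For $x\in Y_{\xi}$ the points $e^{s\xi}x$ stay bounded as $s\to+\infty$.
Therefore $x\notin X$.

Conversely, suppose $h(y)\neq0$ for a positive $h$. Write
$y=\lim e^{s_{j}\xi}y_{j}$ with $y_{j}\in M$. The $s_{j}$ are values of
$\log r^{2}$ near $y$, so they are bounded above, and $|h(y_{j})|\geq c>0$. By
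Lemma~\ref{lem:decay} the $y_{j}$ stay in a compact set, and then the $s_{j}$
are bounded below as well. Hence $y\in X$.

(iv) \emph{The potential.} For $v\in\sigma^{\circ}$ the convex function
$\log r^{2}(e^{sv}x)$ is bounded above as $s\to-\infty$, so it is
nondecreasing. Thus $\Pi\subset P_{\xi}$, and $\eta(\chi)\geq c>0$. It follows
that $M$ is the zero set of a K\"{a}hler $\chi$-potential $\vp$ on $X$, with
$\mu_{\vp}\in P_{+}$. This potential extends plurisubharmonically to $W$, so
$\vp\leq\vp_{0}+C$. The inequality $\vp\geq\psi_{h}-C_{h}$ says that $h$ is
bounded on $M$, and holds by Lemma~\ref{lem:decay}.

The set $\{\vp<0\}$ is a neighborhood of the vertex. Its $|\Omega|^{2}$-volume
is a multiple of $\int_{M}\eta(\chi)e^{-f}$, which is finite by \eqref{eq:mean}
and \eqref{eq:mugrowth}. So $W$ is log terminal. As $K_{W}$ is trivial, the
singularities are canonical, and $(W,T,\xi)$ is a cone triple.

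By Lemma~\ref{lem:slices}, the image of the normalized measure $e^{-f}$ under
$\mu$ has the form \eqref{eq:nu}. Then \eqref{eq:bary} identifies $\zeta$.
Finally, $\omega_{\vp}=d\eta/\eta(\chi)$ on the contact distribution. By
\eqref{eq:basic} and \eqref{eq:mugrowth}, the proper function $\log(1+f)$ has
bounded gradient in this metric, which is therefore complete.
\end{proof}

\section{Stability and Uniqueness}
\label{sec:unique}

Keep the notation of Theorem~\ref{thm:cone}, and let $\fm$ be the probability
measure on $N^{\circ}$ proportional to $e^{-\vp}$. By \eqref{eq:CR} and
Lemma~\ref{lem:slices},
\begin{equation}
d\fm=\frac{\theta_{u}}{d(u)}\,d\nu_{G_{0}}(u)  \label{eq:disint}
\end{equation}
in the coordinates $(z,u)$.

\subsection{The Equality Case of Convexity}

The next lemma replaces the equality case of Berndtsson's theorem \cite{Ber},
which does not apply directly to our unbounded potentials. Only the initial
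potential needs to be smooth.

\begin{lemma}
\label{lem:equality}Let $\Phi_{t}$, $0\leq t\leq1$, be a subgeodesic with
$|\Phi_{t}-\vp|\leq tH$, where $e^{\delta H}\in L^{1}(\fm)$ for some
$\delta>0$. Let $F$ be its right derivative at $t=0$, and let
$\Psi(t)=-\log\int_{N}e^{-\Phi_{t}}$. Then $\Psi'(0)=\int F\,d\fm$. If $\Psi$
is affine, then $F=\pr{\mu_{\vp}}{v}$ almost everywhere, for some $v\in\ft$.
\end{lemma}

\begin{proof}
The first assertion follows from dominated convergence. For the second,
subtract a multiple of $t$ so that $\Psi$ is constant and $\int F\,d\fm=0$. Put
$w_{t}=\Phi_{t}-\vp$. Since $\int e^{-w_{t}}d\fm=1$, dominated convergence
gives
\begin{equation}
\int(w_{t}-tF)\,d\fm=\int(e^{-w_{t}}-1+w_{t})\,d\fm
=\frac{t^{2}}{2}\int F^{2}d\fm+o(t^{2}).  \label{eq:second}
\end{equation}

Let $V$ be a smooth compactly supported $(1,0)$-field on $N^{\circ}$.
Plurisubharmonicity gives, in the sense of distributions,
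\[
\ddot\Phi_{t}\geq2\operatorname{Re}V(\dot\Phi_{t})
-(\Phi_{t})_{j\bar k}V^{j}\overline{V^{k}}.
\]
Integrate this against $2t_{0}^{-2}(t_{0}-t)\,dt\,d\fm$ over $0<t<t_{0}$, and
let $t_{0}\to0$. The left side tends to $\int F^{2}d\fm$, by \eqref{eq:second}.
On the right we move the spatial derivatives onto $V$ and $\fm$, and use that
$\Phi_{t}\to\vp$ and $\dot\Phi_{t}\to F$ in $L^{1}_{\mathrm{loc}}$. We find
\[
\int\bigl(2\operatorname{Re}V(F)-|V|^{2}\bigr)d\fm\leq\int F^{2}d\fm.
\]
As $V$ is arbitrary, $\overline{\partial}F\in L^{2}(\fm)$ and
$\int|\overline{\partial}F|^{2}d\fm\leq\int F^{2}d\fm$.

By \eqref{eq:identities}, compactly supported invariant functions $w$ satisfy
the Bochner identity
\[
\int|Lw|^{2}d\fm=\int|\overline{\partial}\nabla^{1,0}w|^{2}d\fm
+\int|\overline{\partial}w|^{2}d\fm.
\]
Since $N^{\circ}$ is complete, $L$ is essentially self-adjoint, and the
identity extends to its domain. So $-L\geq1$ on invariant functions of mean
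zero. It follows that $LF=-F$ and that $\nabla^{1,0}F$ is holomorphic.

The real function $F$ is therefore the Hamiltonian, for the contact form
$\eta/\eta(\chi)$, of a CR vector field on $M$ commuting with $T$. This field
preserves $\xi$ and $\zeta$, and hence $\eta$, $g$ and $f$. It lies in $\ft$
because $T$ is maximal.
\end{proof}

We build subgeodesics from envelopes, in the manner of Ross--Witt Nystr\"{o}m
\cite{RWN} and Darvas--Rubinstein \cite{DR}, taking the envelopes on $B$
separately for each $u$. Suppose we are given $d(u)\varpi$-subharmonic
functions $v_{u,\lambda}\leq v_{u}$, where $u$ runs over the interior of
$P_{+}$ and $\lambda$ over a set of real numbers depending on $u$. On
$W^{\circ}$ put
\begin{equation}
\Phi_{t}={\sup_{u,\lambda}}^{*}\bigl(\rho_{u}+v_{u,\lambda}+\pr{u}{s}
+\lambda t\bigr),  \label{eq:envelope}
\end{equation}
where the star denotes upper semicontinuous regularization. In both
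applications $\Phi_{t}\leq\vp_{0}+C$ for bounded $t$, so $\Phi_{t}$ extends to
a subgeodesic on $W\setminus\{0\}$. At a point with coordinates $(z,u)$,
\begin{equation}
v_{u,\lambda}(z)=v_{u}(z)\quad\Longrightarrow\quad
\Phi_{t}\geq\vp+\lambda t.  \label{eq:contact}
\end{equation}

\subsection{Necessity of Stability}

\begin{theorem}
\label{thm:necessity}The cone triple of a soliton is stable.
\end{theorem}

\begin{proof}
Let the rank be two. Fix $p\in\PP$, which we may add to $\Sigma$. For
$0\leq e<d(u)$ put $\lambda=e-\cD_{p}(u)-a_{p}-1$. Let $v_{u,\lambda}$ be the
largest $d(u)\varpi$-subharmonic function below $v_{u}$ with Lelong number at
least $e$ at $p$. Define $\Phi_{t}$ for $t\geq0$ by \eqref{eq:envelope}. The
numbers $\lambda$ are bounded, and $v_{u,\lambda}=v_{u}$ when $e=0$. Hence
$|\Phi_{t}-\vp|\leq Ct$. Let $F$ and $\Psi$ be as in Lemma~\ref{lem:equality}.

Let $z$ be a coordinate centered at $p$. On a fixed small disc, the function
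$\rho_{u}+v_{u,\lambda}-(\lambda+a_{p}+1)\log|z|^{2}$ is subharmonic, and it is
uniformly bounded above on the boundary. Therefore
$\Phi_{t}\leq-(a_{p}+1)t+C$ where $e^{-t}\leq|z|^{2}\leq2e^{-t}$ and
$|s|\leq1$. By \eqref{eq:measure}, this region contributes at least a fixed
positive amount to $\int e^{-\Phi_{t}}$. The convex function $\Psi$ is thus
bounded above. So $\Psi'(0)\leq0$, with equality only if $\Psi$ is constant.

The function $e\Gamma_{p}-C_{u}$ is a competitor in the definition of
$v_{u,\lambda}$. So the measure of $v_{u,\lambda}$ has mass exactly $e$ on
$\Sigma$. By (P6) and \eqref{eq:contact},
\begin{equation}
\theta_{u}\{F\geq\lambda\}\geq d(u)-e.  \label{eq:tail}
\end{equation}
Integrating in $e$, and using \eqref{eq:disint} and \eqref{eq:bsum}, we obtain
\begin{equation}
\Psi'(0)\geq\int\Bigl(\frac{d(u)}{2}-\cD_{p}(u)\Bigr)d\nu_{G_{0}}-a_{p}-1
=b_{p}-\frac12\sum_{p'}b_{p'}.  \label{eq:slope}
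\end{equation}

Suppose the right side is nonnegative. Then $\Psi$ is constant, and by
Lemma~\ref{lem:equality} the function $F$ depends only on $u$. Letting
$e\to d(u)$ in \eqref{eq:tail}, we see that $d(u)/2$ can be replaced by $d(u)$
in the integral in \eqref{eq:slope}. Then $\Psi'(0)>0$, a contradiction.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}
\label{thm:unique}Two solitons with isomorphic cone triples are isomorphic.
\end{theorem}

\begin{proof}
Identify the triples. Let $\vp^{0},\vp^{1}$ be the $\chi$-potentials of the two
solitons, with data $v^{i}_{u}$, $\theta^{i}_{u}$ and $\fm_{i}$. By
Theorem~\ref{thm:cone}, both solve \eqref{eq:CR} for the same $G_{0}$.

For $\lambda\in\R$ let $v_{u,\lambda}$ be the largest $d(u)\varpi$-subharmonic
function below $\min(v^{0}_{u},v^{1}_{u}-\lambda)$. In rank three it is just
the minimum. Define $\Phi_{t}$ for $0\leq t\leq1$ by \eqref{eq:envelope}. Then
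$\Phi_{t}\leq(1-t)\vp^{0}+t\vp^{1}$. Since each $v^{0}_{u}-v^{1}_{u}$ is
bounded, \eqref{eq:contact} and its analogue at $t=1$ show that $\Phi_{t}$ joins
$\vp^{0}$ to $\vp^{1}$ on $W^{\circ}$. By convexity, its derivatives at the two
endpoints satisfy $F_{0}\leq\vp^{1}-\vp^{0}\leq F_{1}$.

The function $v_{u,\lambda}$ is bounded, so by (P6)
\[
\theta^{0}_{u}\{v_{u,\lambda}=v^{0}_{u}\}
+\theta^{1}_{u}\{v_{u,\lambda}=v^{1}_{u}-\lambda\}\geq d(u).
\]
We have $F_{0}\geq\lambda$ on the first set and $F_{1}\leq\lambda$ on the
second. Hence \eqref{eq:disint} gives
\begin{equation}
\fm_{0}\{F_{0}<\lambda\}\leq\fm_{1}\{F_{1}\leq\lambda\}\qquad
\text{for all }\lambda\in\R.  \label{eq:dominance}
\end{equation}

By (P3), $e^{\delta(\vp_{0}-\vp^{i})}\in L^{1}(\fm_{i})$ for some $\delta>0$.
So the positive part of $\vp^{1}-\vp^{0}$ has an exponential moment for
$\fm_{0}$, and its negative part has one for $\fm_{1}$. By
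\eqref{eq:dominance} and $F_{1}\geq\vp^{1}-\vp^{0}$, the negative part of
$F_{0}$ has an exponential moment for $\fm_{0}$. Since
$F_{0}\leq(\Phi_{t}-\vp^{0})/t\leq\vp^{1}-\vp^{0}$, Lemma~\ref{lem:equality}
applies at $t=0$. By symmetry it applies at $t=1$.

Now \eqref{eq:dominance} gives $\Psi'(0)\geq\Psi'(1)$. By (P1), $\Psi$ is
affine, so $F_{0}=\pr{\mu_{\vp^{0}}}{v}$ for some $v\in\ft$, and
$\Psi'=\pr{\gamma}{v}$. The inequality
$\Phi_{t}\geq\vp^{0}+t\pr{\mu_{\vp^{0}}}{v}$ holds almost everywhere, and hence
everywhere on $X$. Therefore $\Phi_{t}(e^{-tv}x)\geq\vp^{0}(x)-O(t^{2})$. The
left side is convex in $t$ and equals $\vp^{0}(x)$ at $t=0$, so
$\vp^{1}\circ e^{-v}\geq\vp^{0}$. On the other hand, by \eqref{eq:measure},
\[
\int_{N}e^{-\vp^{1}\circ e^{-v}}=e^{\pr{\gamma}{v}-\Psi(1)}
=\int_{N}e^{-\vp^{0}}.
\]
Thus $\vp^{1}\circ e^{-v}=\vp^{0}$. The biholomorphism $e^{-v}$ carries one
hypersurface to the other and preserves $\xi$ and $\zeta$. It is an isomorphism
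of solitons.
\end{proof}

\section{Existence of Complete Solitons}
\label{sec:exist}

\begin{theorem}
\label{thm:exist}For every stable cone triple there is a $T$-invariant soliton
with Reeb field $\xi$, potential $\eta(\zeta)+\mathrm{const}$, and K\"{a}hler
cone $X=W\setminus Y_{\xi}$.
\end{theorem}

The proof occupies this section. Constants do not depend on the parameter $\ve$
introduced below.

\subsection{Compact Approximations}

Put $\kappa=\pr{\gamma}{\zeta}>0$ and $\hat\zeta=\zeta/\kappa$. On
$P_{\hat\zeta}$ write $\ell=\pr{u}{\xi}$. Where $\ell>0$ we have
\[
G_{0}=e^{-q(\ell)},\qquad q(\ell)=\frac{\kappa}{\ell}+4\log\ell.
\]
For small $\ve>0$ choose a smooth function $q_{\ve}$ on $\R$ with
\begin{equation}
q_{\ve}=q\ \text{ for }\ell\geq\ve,\qquad
q_{\ve}''\geq\kappa\ve^{-3}\ \text{ for }\ell\leq\ve.  \label{eq:qeps}
\end{equation}
Then $q_{\ve}'\leq q'(\ve)<0$ for $\ell\leq\ve$, and $e^{-q_{\ve}}\to G_{0}$
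uniformly on $P_{\hat\zeta}$. Minimizing a strictly convex function as in
Lemma~\ref{lem:zeta}, we find $\alpha_{\ve}\to0$ in $\ft$ such that
\[
G_{\ve}=\exp\bigl(-q_{\ve}(\ell)+\pr{u}{\alpha_{\ve}}\bigr)\quad
\text{on }P_{\hat\zeta}
\]
defines a balanced weight function. It is smooth and positive, and
$G_{\ve}\to G_{0}$ uniformly on $P$. In particular
$b_{p}(G_{\ve})\to b_{p}$.

The next estimate is the only place in this section where stability is used.
In rank three it is the estimate of Berman--Berndtsson \cite{BB}.

\begin{proposition}
\label{prop:coercive}There are $\delta,C>0$ such that, for all small $\ve$,
every K\"{a}hler $\chi$-potential on $W\setminus\{0\}$ has a $T_{\C}$-translate
$\vp$ with
\begin{equation}
\vp\leq\vp_{0}+C,\qquad
\log\int_{N}e^{-\vp}\leq-(1-\delta)E_{G_{\ve}}(\vp)+C.  \label{eq:coercive}
\end{equation}
\end{proposition}

\begin{proof}
Write $G=G_{\ve}$ and $V=\int_{P}G(u)d(u)\,du$. A bar denotes the average in $u$
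with respect to $\nu_{G}$.

(i) \emph{Normalization.} Translations add arbitrary affine functions of $u$ to
$\vp_{u}$. So we can arrange that the concave function
$A(u)=\int_{B}\vp_{u}\,\varpi$ attains its maximum at $\gamma$, and that
$A(\gamma)=0$. Then $\sup v_{u}\leq\int v_{u}\,\varpi+C\leq C$ for all $u$. By
\eqref{eq:ref}, $\vp\leq\vp_{0}+C$.

(ii) \emph{The energy.} Along a path of potentials, $\dot v_{u}(z)$ is the
value of $\dot\vp$ at the point with coordinates $(z,u)$. The derivative of
$d(u)\int v_{u}\,\varpi-\frac12\|v_{u}\|^{2}$ is $\int\dot v_{u}\,\theta_{u}$.
For $\vp=\vp_{0}$ the former quantity is uniformly bounded, because $v_{u}$ is
uniformly bounded by \eqref{eq:ref}. Lemma~\ref{lem:slices} therefore gives
\begin{equation}
-E_{G}(\vp)=a+I+O(1),\qquad a=-\bar A\geq0,\quad
I=\frac{1}{2V}\int_{P}G\,\|v_{u}\|^{2}du.  \label{eq:energy}
\end{equation}
By the Cauchy--Schwarz inequality,
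\begin{equation}
\|\bar v\|^{2}\leq\Bigl(\frac1V\int_{P}G(u)d(u)\|v_{u}\|\,du\Bigr)^{2}
\leq2\bar d\,I.  \label{eq:CS}
\end{equation}

(iii) \emph{Integration in $s$.} Fix $z$ and put $j=\vp_{\gamma}-\bar\vp$.
Subtract from $u\mapsto\vp_{u}(z)$ its supporting affine function at $\gamma$.
The result is concave and nonpositive. Its average is $-j$, because $G$ is
balanced. The density of $\nu_{G}$ has a uniform positive lower bound near
$\gamma$. So on a fixed ball about $\gamma$ the result is at least
$-Cj|u-\gamma|$. Taking $|u-\gamma|$ comparable to $1/(1+j)$ in
$\vp\geq\vp_{u}+\pr{u}{s}$, we obtain
\[
\vp(z,s)-\pr{\gamma}{s}\geq\vp_{\gamma}(z)-1+\frac{c|s-s_{0}|}{1+j}
\]
on $\ft/\R\chi$, for some $s_{0}$. Hence, for $0<\delta\leq\frac12$,
\begin{equation}
\int e^{-\vp+\pr{\gamma}{s}}ds\leq C(1+j)^{2}e^{-\vp_{\gamma}}
\leq Ce^{-(1-\delta)\bar\vp-\delta\vp_{\gamma}}.  \label{eq:fiber}
\end{equation}
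In rank three $I=0$, $\vp_{\gamma}=0$ and $\bar\vp=-a$, and the proof is
finished.

(iv) \emph{Integration over $\PP$.} By \eqref{eq:bsum}, stability says that
$\int d(u)\,d\nu_{G_{0}}<2(1-\max b_{p})$. Fix $b'$ and $b$ with
$\max b_{p}<b'<b$ and $\int d(u)\,d\nu_{G_{0}}<2(1-b)$. Put
$\delta'=\sqrt{\delta}$. Choose $\delta$ so small that, for all small $\ve$,
\[
b_{p}(G)\leq(1-\delta')b',\qquad\bar d\leq2(1-\delta)(1-\delta')(1-b),\qquad
\delta'd(\gamma)<1.
\]
The mean of $v_{\gamma}$ is bounded, so the last inequality and Green's formula
bound $\int e^{-\delta'v_{\gamma}}\varpi$. Also
$-a_{p}-\cD_{p}(\gamma)\leq b_{p}(G)$, by Jensen's inequality. Now
\eqref{eq:measure}, \eqref{eq:fiber} and H\"{o}lder's inequality give
\begin{align*}
\int_{N}e^{-\vp}&\leq C\int\exp\Bigl(-(1-\delta)\bar v-\delta v_{\gamma}
-\sum b_{p}(G)\Gamma_{p}\Bigr)\varpi\\
&\leq C\Bigl(\int\exp\Bigl(-\frac{1-\delta}{1-\delta'}\,\bar v
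-b'\sum\Gamma_{p}\Bigr)\varpi\Bigr)^{1-\delta'}.
\end{align*}
The mean of $\bar v$ is $-a+O(1)$. By (P5) and \eqref{eq:CS},
\[
\log\int_{N}e^{-\vp}\leq(1-\delta)a+\frac{\|\bar v\|^{2}}{4(1-\delta')(1-b)}+C
\leq(1-\delta)(a+I)+C.
\]
Together with \eqref{eq:energy} this proves \eqref{eq:coercive}.
\end{proof}

Inequality \eqref{eq:coercive} reads
$\mathbf{D}_{G_{\ve}}\geq-\delta E_{G_{\ve}}-C$. By (P2) there is a minimizer
$\vp_{\ve}$, which we translate so that \eqref{eq:coercive} holds. Comparison
with $\vp_{0}$ bounds $\mathbf{D}_{G_{\ve}}(\vp_{\ve})$ from above, and hence
$-E_{G_{\ve}}(\vp_{\ve})\leq C$. Thus
\begin{equation}
\vp_{\ve}\leq\vp_{0}+C,\qquad C^{-1}\leq\int_{N}e^{-\vp_{\ve}}\leq C.
\label{eq:integral}
\end{equation}
The compact hypersurface $S_{\ve}=\{\vp_{\ve}=0\}$ solves \eqref{eq:CR} for
$G_{\ve}$. By \eqref{eq:integral}, the constant $c_{\ve}$ in this equation lies
in a fixed compact subset of $(0,\infty)$.

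If $\xi\in\sigma^{\circ}$, then $G_{\ve}=G_{0}$ for small $\ve$, and
Theorem~\ref{thm:exist} is proved. Assume from now on that
$\xi\notin\sigma^{\circ}$.

\subsection{A Priori Estimates}

Put $w=\vp_{\ve}-\vp_{0}$. By (P3) we can restrict to a sequence $\ve\to0$
along which $e^{-w}$ is bounded in $L^{p}$ for some $p>1$. The first estimate
compares $\vp_{\ve}$ with the solution of an auxiliary equation, a device
familiar from \cite{GPT}.

\begin{lemma}
\label{lem:C0}For every positive $h$ there is $C_{h}$ such that $|h|\leq C_{h}$
on all the $S_{\ve}$.
\end{lemma}

\begin{proof}
Fix $1<p'<p$. By (P4), the equation
$(\omega_{0}+\ddb v)^{2}=c'e^{-p'w}\omega_{0}^{2}$ has an invariant solution
with $|v|\leq C$, where the normalizing constant satisfies $c'\geq C^{-1}$. Put
$\psi=(1-t)\psi_{h}+t(\vp_{0}+v)$. Since $\mu_{\psi_{h}}$ is a fixed point of
$P_{+}$ and $\mu_{\vp_{0}+v}\in P$, we can fix $t>0$ so small that
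$\pr{\mu_{\psi}}{\xi}\geq c>0$.

The function $\vp_{\ve}-\psi$ on $N$ attains its minimum at a point where
$h\neq0$. There $\mu_{\vp_{\ve}}=\mu_{\psi}$, so
$G_{\ve}(\mu_{\vp_{\ve}})\geq C^{-1}$. Also
$\omega_{\vp_{\ve}}\geq t(\omega_{0}+\ddb v)$. Comparing the two equations gives
$e^{-p'w}\leq Ce^{-w}$, that is, $w\geq-C$ at this point. As
$\psi\leq\vp_{0}+C$, the minimum of $\vp_{\ve}-\psi$ is at least $-C$. Hence
$\vp_{\ve}\geq\psi_{h}-C$ everywhere.
\end{proof}

\emph{For the rest of this section all potentials, including $\vp_{0}$ and
$\psi_{h}$, are $\hat\zeta$-potentials.} We compute in transverse charts and
apply the maximum principle on the compact link, so $\hat\zeta$ need not be
rational. Let $\vp$ be the potential of $S_{\ve}$, and put
$\omega=\omega_{\vp}$ and $\ell=\pr{\mu_{\vp}}{\xi}$.

The first bound in \eqref{eq:integral} says that $S_{\ve}$ avoids a fixed
neighborhood of the vertex. With Lemma~\ref{lem:C0} it gives
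\begin{equation}
\psi_{h}-C_{h}\leq\vp\leq\vp_{0}+C\qquad\text{for all positive }h.
\label{eq:C0}
\end{equation}
For a fixed smooth function $F_{0}$, equation \eqref{eq:CR} reads
\begin{equation}
G_{\ve}(\mu_{\vp})\,\omega^{2}=c_{\ve}e^{\vp_{0}-\vp+F_{0}}\omega_{0}^{2}.
\label{eq:MA}
\end{equation}
Also $L=\Delta_{\omega}-q_{\ve}'(\ell)V_{\xi}+V_{\alpha_{\ve}}$, and
$L\ell=1-\ell$ by \eqref{eq:identities}. The function $\ell$ is uniformly
bounded.

\begin{lemma}
\label{lem:gradient}$|\partial\ell|_{\omega}^{2}\leq C\max(\ell,\ve)^{2}$.
\end{lemma}

\begin{proof}
Let $V=V_{\xi}$ and $U=|V|^{2}=|\partial\ell|^{2}$. Since $V$ is holomorphic,
$\Delta_{\omega}\log U\geq-\Ric(V,\overline{V})/U$ where $U>0$. For $v\in\ft$
the fields $V$ and $V_{v}$ commute, so
\[
\pr{\mu_{\vp}}{v}_{j\bar k}V^{j}\overline{V^{k}}=\pr{\nabla_{V}V_{v}}{V}
=\pr{\nabla_{V_{v}}V}{V}=V_{v}(U).
\]
By \eqref{eq:identities},
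$\Ric(V,\overline{V})=U-q_{\ve}''U^{2}-q_{\ve}'V(U)+V_{\alpha_{\ve}}(U)$.
Therefore
\[
L\log U\geq-1+q_{\ve}''U.
\]

Choose a smooth function $\beta(\ell)$, uniformly comparable to
$\max(\ell,\ve)$, with $|\beta'|+\beta|\beta''|\leq C$. By \eqref{eq:qeps},
$q_{\ve}''\geq c\beta^{-3}-C$. For a large fixed $A$ we get
\begin{align*}
L\bigl(\log U-2\log\beta+A\ell^{2}\bigr)
&\geq\bigl(c\beta^{-3}-C\beta^{-2}+2A\bigr)U-C_{A}\beta^{-1}\\
&\geq\tfrac{c}{2}\beta^{-3}U-C_{A}\beta^{-1}.
\end{align*}
So $U\leq C\beta^{2}$ at a maximum point of $\log U-2\log\beta+A\ell^{2}$, and
hence everywhere.
\end{proof}

The second order estimate uses Tsuji's trick \cite{Tsu}. The barrier has
$\pr{\mu_{\psi}}{\xi}>0$, so it also absorbs the unbounded drift.

\begin{lemma}
\label{lem:C2}On each compact subset of $X$ we have
$C^{-1}\omega_{0}\leq\omega\leq C\omega_{0}$ and $\ell\geq C^{-1}$, for all
small $\ve$.
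\end{lemma}

\begin{proof}
Let $Q=\tr_{\omega_{0}}\omega$. The Aubin--Yau inequality is
\[
\Delta_{\omega}\log Q\geq Q^{-1}\Delta_{\omega_{0}}
\log(\omega^{2}/\omega_{0}^{2})-C\tr_{\omega}\omega_{0}.
\]
Since $\ddb\pr{\mu_{\vp}}{v}=\mathcal{L}_{V_{v}}\omega$, we have
$\Delta_{\omega_{0}}\pr{\mu_{\vp}}{v}=V_{v}(Q)+O(|v|Q)$. By
Lemma~\ref{lem:gradient} and $q_{\ve}''\geq-C$,
\[
q_{\ve}''\,|\partial\ell|^{2}_{\omega_{0}}\geq
-CQ|\partial\ell|^{2}_{\omega}\geq-CQ.
\]
Inserting \eqref{eq:MA} and using $Q^{-1}\leq\tr_{\omega}\omega_{0}$, we obtain
\begin{equation}
L\log Q\geq-C\bigl(1+|q_{\ve}'|+\tr_{\omega}\omega_{0}\bigr).  \label{eq:AY}
\end{equation}

Fix a positive $h$. For large $k$ all the functions $h^{k}x_{j}$ are positive.
Apply \eqref{eq:C0} to them and to $h$, take convex combinations, and maximize
over $j$. For small $t>0$ this gives
\begin{equation}
\vp\geq(1-2t)\psi_{h}+2t\vp_{0}-C.  \label{eq:barrier}
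\end{equation}
Put $\psi=(1-t)\psi_{h}+t\vp_{0}$. Fix $t$ and $c_{0}>0$ so small that
$\pr{\mu_{\psi}}{\xi}\geq2c_{0}$, and $q_{\ve}'<0$ for $\ell\leq c_{0}$. As
$q_{\ve}'$ is bounded for $\ell\geq c_{0}$, we have on $\{h\neq0\}$
\begin{equation}
\begin{split}
L(\psi-\vp)&\geq t\tr_{\omega}\omega_{0}
-q_{\ve}'\bigl(\pr{\mu_{\psi}}{\xi}-\ell\bigr)-C\\
&\geq c\bigl(|q_{\ve}'|+\tr_{\omega}\omega_{0}\bigr)-C.
\end{split}
\label{eq:Lbarrier}
\end{equation}

Take a large $A\geq1/t$, and consider a maximum point of $\log Q+A(\psi-\vp)$.
By \eqref{eq:AY} and \eqref{eq:Lbarrier},
$|q_{\ve}'|+\tr_{\omega}\omega_{0}\leq C$ there. The bound on $q_{\ve}'$ gives
positive lower bounds for $\ell$ and $G_{\ve}$ at this point. Hence
$Q=(\omega^{2}/\omega_{0}^{2})\tr_{\omega}\omega_{0}\leq Ce^{\vp_{0}-\vp}$ there.
By \eqref{eq:C0} and \eqref{eq:barrier}, the maximum is at most
\[
C+(\vp_{0}-\vp)+A(\psi-\vp)\leq C+(1-At)(\vp_{0}-\psi_{h})\leq C.
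\]
So $Q$ is locally uniformly bounded on $\{h\neq0\}$, and these sets cover $X$.
Now \eqref{eq:MA} gives a local positive lower bound for $G_{\ve}(\mu_{\vp})$,
and hence for $\ell$. Since $G_{\ve}\leq C$, it also gives a local positive
lower bound for $\omega^{2}/\omega_{0}^{2}$.
\end{proof}

\subsection{Completeness}

By Lemma~\ref{lem:C2} the potentials are locally bounded in $C^{1,\alpha}$. The
Evans--Krylov estimate for H\"{o}lder right sides \cite{Wan} and the Schauder
estimates then apply to \eqref{eq:MA}. A subsequence converges smoothly on $X$
to a K\"{a}hler $\hat\zeta$-potential, again denoted by $\vp$. It satisfies
\eqref{eq:C0}, $\ell>0$ and $|\partial\ell|^{2}\leq C\ell^{2}$, and the
connected hypersurface $M=\{\vp=0\}\subset X$ solves \eqref{eq:CR} for $G_{0}$.

As $\ell>0$, the field $\xi$ is the Reeb field of a Sasakian structure on $M$.
This structure solves \eqref{eq:soliton} with $\lambda=2$ and
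$f=\eta(\zeta)=\kappa/\ell$.

\begin{lemma}
\label{lem:proper}The function $f$ is proper on $M$.
\end{lemma}

\begin{proof}
Fix $c>0$ and let $x\in M$ satisfy $\ell(x)\geq c$. Put
$y_{j}=\psi_{x_{j}}(x)\in[-\infty,\infty)$ and
$\ell_{j}=\pr{\mu_{\psi_{x_{j}}}}{\xi}$. Convexity gives
$\vp(e^{s\xi}x)\geq cs$ for $s\geq0$. By \eqref{eq:C0},
\[
\inf_{s\geq0}\max_{j}\bigl(y_{j}+(\ell_{j}-c)s\bigr)\geq-C.
\]
By linear programming duality there is a probability vector $(t_{j})$ with
\begin{equation}
\sum t_{j}\ell_{j}\geq c,\qquad\sum t_{j}y_{j}\geq-C.  \label{eq:LP}
\end{equation}

For a monomial $h$ in the generators, $\psi_{h}(x)$ is a convex combination of
the $y_{j}$. The coefficient vectors that occur are dense in each face of the
simplex. Hence the set of probability vectors $(t_{j}')$ with
$\sum t'_{j}\ell_{j}\geq c/2$ lies in the convex hull of the coefficient
vectors of finitely many positive monomials. By \eqref{eq:C0},
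$\sum t'_{j}y_{j}\leq C$ on this set.

Apply this to $(1-\tau)(t_{j})+\tau e_{i}$, with $\tau>0$ small and fixed. With
\eqref{eq:LP} it gives $y_{i}\leq C$ for every $i$. By \eqref{eq:LP} there is
also an index $j$ with $\ell_{j}>0$ and $t_{j}\geq C^{-1}$, and for this index
$y_{j}\geq-C$. So $x$ lies in a fixed compact subset of $W\setminus Y_{\xi}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:exist}]
On the contact distribution $d\eta=\omega/\ell$. Therefore
\[
|\nabla f|^{2}=4\ell\,|\partial f|^{2}_{\omega}
=4\kappa^{2}\ell^{-3}|\partial\ell|^{2}_{\omega}\leq Cf.
\]
The function $\sqrt f$ is proper and Lipschitz, so $M$ is complete.

Since $\vp$ increases strictly along $e^{s\xi}$, this flow embeds the
K\"{a}hler cone of $M$ holomorphically as an open subset of $X$. The flow
$e^{s\zeta}$ is complete on this subset, by the gradient bound, and every orbit
of $e^{s\zeta}$ in $X$ meets $M$. So the cone is all of $X$. Adding a constant
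to $f$ gives \eqref{eq:normal}.
\end{proof}

\section{The Classification and Examples}
\label{sec:examples}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Theorem~\ref{thm:exist}. The soliton is simply connected because
the smooth locus of $W$ is simply connected and $Y_{\xi}$ has codimension at
least two.

We check that $T$ is a maximal torus of automorphisms of $M(W,T,\xi)$.
Otherwise $T$ has rank two and lies in a torus $T'$ of rank three. Then $T'$
acts on $W$, and $T'/T$ acts nontrivially on $\PP$, preserving the numbers
$b_{p}$. So at most two of them are nonzero, which contradicts
\eqref{eq:stable}. Hence Theorem~\ref{thm:cone} attaches to $M(W,T,\xi)$ the
triple $(W,T,\xi)$ itself. Maximal tori of a compact group are conjugate, so
isomorphic solitons have isomorphic triples.

Let $M$ be simply connected with nonconstant potential, and suppose it is not
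the Heisenberg model. By Lemma~\ref{lem:heisenberg} and
Theorem~\ref{thm:cone} it has a cone triple. The triple is stable by
Theorem~\ref{thm:necessity}, and $M\cong M(W,T,\xi)$ by
Theorem~\ref{thm:unique}. This proves (2). Part (3) follows from (1), since
$Y_{\xi}=\{0\}$ exactly when $\xi\in\sigma^{\circ}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
If $f$ is constant, a $D$-homothety makes $M$ Einstein with positive constant,
so $M$ is compact. Theorem~\ref{thm:main} therefore applies to the universal
cover of a noncompact soliton. The deck group is a discrete group of
automorphisms, and the automorphism group of $M(W,T,\xi)$ is compact.

The flow $e^{s\chi}$ identifies $M(W,T,\xi)$ with the complement of $Y_{\xi}$
in the link. The image of $Y_{\xi}\setminus\{0\}$ in $N$ is nonempty and
finite. It consists of the points whose forward trajectory under $e^{s\xi}$
stays in $\{\pr{\mu_{\vp_{0}}}{\xi}\leq0\}$. So it consists of critical points
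of $\pr{\mu_{\vp_{0}}}{\xi}$ and contains their descending manifolds. It is
therefore the minimum set of this moment map, which is connected. Thus it is a
single point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbifold}]
Let $Z$ be such a shrinker, scaled so that $\lambda=2$. The volume form
$e^{-f}\omega^{2}$ defines a metric on $K_{Z}^{-1}$ with curvature $2\omega$.
The unit circle bundle of $K_{Z}$ is then a soliton. Its universal cover $M$ is
a principal $\R$- or circle orbibundle over $Z$, because $Z$ is simply
connected. In the first case $Z$ is Gaussian, by Lemma~\ref{lem:heisenberg}.

Conversely, the leaf space of a simply connected quasi-regular soliton $M$ is a
complete simply connected shrinker. Contracting $\Omega$ with $\xi$ exhibits
$M$ as the universal cover of its canonical circle bundle. The corollary now
follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
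The hypersurface $W$ has an isolated canonical singularity. Its link is
$\#(k-1)(\mathbb{S}^{2}\times\mathbb{S}^{3})$; see \cite{BG}. The torus has
rank two, $\gamma$ is the weight of $z_{1}z_{2}$, and $Y_{\xi}$ is the
$x$-axis. Removing a circle from the link does not change its second Betti
number.

The map to $\PP$ is $[z_{1}:z_{2}]$. Over each root of $Q$ there are two
reduced prime divisors, given by $x=0$ and by $y=0$. Over every other point
there is one. Let $e(u)$ be the degree in $x$ minus the degree in $y$. Up to
linear functions, $\cD_{p}=\min(0,e)$ at the roots and $\cD_{p}=0$ elsewhere,
and all $m_{p}=1$. Since $e(\gamma)=0$, we have
$b_{p}=\int\max(0,-e)\,d\nu>0$ at each root, and $b_{p}=0$ elsewhere. So
\eqref{eq:stable} holds for $k\geq3$. The triple determines the set of roots up
to $\mathrm{PGL}_{2}(\C)$, and Theorem~\ref{thm:main} gives the remaining
assertions.
\end{proof}

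\subsection{Further Examples}

\begin{example}
\label{ex:toric}A triple of rank three is given by a convex lattice polygon
$\Delta\subset\R^{2}\times\{1\}$, whose vertices generate $\mathbb{Z}^{3}$, and
a point $\xi\in\R^{2}\times\{1\}$. The condition on $Y_{\xi}$ says that no
vertex lies in the convex hull of $\xi$ and the other vertices. Each such pair
gives exactly one soliton, which is noncompact when $\xi$ is not interior to
$\Delta$. It is smooth when every edge having $\xi$ strictly on its inner side
has lattice length one.

For $W=\C^{3}$, the weights $(1,1,-1)$ give the lift of the
Feldman--Ilmanen--Knopf shrinker \cite{FIK}, and the weights
$(\frac12,\frac12,0)$ give the lift of $\PP\times\C$. The shrinker of
\cite{BCCD} corresponds to the polygon with vertices $(1,0)$, $(1,1)$, $(0,1)$,
$(-1,0)$ and the point $(0,0)$.
\end{example}

\begin{example}
\label{ex:unstable}Let $W=\{xy=z_{1}^{k}+z_{2}^{l}\}$, where $2\leq k<l$ are
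coprime. The weights of $\xi$ on $x$ and $y$ satisfy
$\xi_{x}+\xi_{y}=kl/(k+l)$, and we may assume $\xi_{y}\geq\xi_{x}$. The map to
$\PP$ is $z_{1}^{k}/z_{2}^{l}$. With $e$ as above, the nonzero $b_{p}$ are
\[
1-\frac1k,\qquad1-\frac1l,\qquad b=\int\max(0,-e)\,d\nu.
\]
Their sum is less than two, so the triple is stable exactly when
$b>\frac1k-\frac1l$. On $P_{\xi}$ we have $e\geq-1/\xi_{y}$, whence
$b\leq1/\xi_{y}$. Thus for $\xi_{y}\geq kl/(l-k)$ the triple comes from no
soliton, although $W\setminus Y_{\xi}$ is smooth. All these $\xi$ lie outside
the Reeb cone.

For $\xi_{x}=\xi_{y}$ we have $\zeta\in\R\xi$ by symmetry. Then $\nu$ is the
triangular distribution on $|e|\leq1/\xi_{y}$, and $b=(k+l)/(3kl)$. The
criterion becomes $l<2k$, which is the condition of Collins--Sz\'{e}kelyhidi
\cite{CS} for a Sasaki--Einstein metric on this link.
\end{example}

\end{document}
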